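# Topological Anderson Insulators in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an i.i.d. random potential can turn a trivial band insulator into a time-reversal invariant topological insulator. In the Bernevig–Hughes–Zhang model and its three-dimensional counterpart, disorder of small strength $\lambda$ moves the transition between the two $\mathbb Z_2$ phases from mass zero to a mass $m_c\asymp\lambda^2$. We establish a mobility gap with the predicted index on both sides of $m_c$, outside a window of width $e^{-c/\lambda}$ in two dimensions and $e^{-c/\lambda^2}$ in three. Localization fails somewhere inside this window. The disorder-induced phase has no spectral gap, and its index is computed by deforming Fredholm operators within the mobility gap.

## 1 Introduction

Disorder is usually regarded as something a topological insulator has to survive. In 2009, Li, Chu, Jain and Shen [20] found numerically that it can also create one: a trivial insulator acquires a non-trivial $\mathbb Z_2$ index when a random potential is switched on. They called the resulting phase the *topological Anderson insulator*. Groth et al. [16] explained it through the self-consistent Born approximation, in which disorder renormalizes the Dirac mass and can change its sign. The same effect was then predicted in three dimensions [17].

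Mathematical results on this phase are scarce. For one-dimensional chiral chains it can be read off from Lyapunov exponents [23, 14]. In two dimensions, Bal and Dang [6] proved by homogenization that a rapidly oscillating *periodic* perturbation can change the phase of a Dirac operator. The results on random operators in [7, 1, 13], and most recently [25], start from a clean system that is already topological. To our knowledge, the phase of [20, 16, 17] has not been shown to exist for an i.i.d. potential. We prove that it does, and locate its boundary at weak disorder up to an exponentially small uncertainty.

The difficulty is a mismatch of scales. A potential of size $\lambda$ shifts the mass only by order $\lambda^2$. By the time the shift matters, the spectral gap has been filled completely. The index must therefore be evaluated in a mobility gap, and for a $\mathbb Z_2$ index no local trace formula is available.

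Like Bols, Schenker and Shapiro [10], we work with the Fredholm operator itself and deform it. For constancy in the Fermi energy we use the argument of [10], which shows that localized states contribute nothing, by evaluating the flux operator at their localization centers. That paper asks for models in which a non-trivial index survives the closing of the spectral gap. Here the clean model is trivial, and the index has to be created. We compute it by deforming the mass until a spectral gap opens.

This requires a mobility gap along the whole deformation, which is the main analytic task. The new observation is that, for the resolvent $R$, the quantity
$$\Big(\max_x\|R1_x\|_2\Big)^{-1}$$
is a globally $\lambda$-Lipschitz function of the potential. From this we deduce that the exact self-energy is a Lipschitz function of momentum, mass and energy, with a small constant. The critical point is then a fixed point of a contraction.

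Combining concentration of measure with continuity in the spectral parameter is familiar from random matrix theory, and was applied to the Anderson model in [9]. Earlier work on renormalized gaps used Feynman diagrams, which reach a distance $\lambda^{4-\epsilon}$ from the shifted band edge of the three-dimensional Anderson model [11], or a hierarchical approximation [4].

In the physics literature, disorder at a Dirac point is known to be marginal in two dimensions [21] and to act through rare regions in three [24]. Both mechanisms produce exponentially small scales. The topological Anderson insulator has been observed in atomic wires [22] and in photonic lattices [30].

Section 2 defines the index and Section 3 the model. Section 4 states the main result, Theorem 4.1, and reduces it to a finite-volume estimate, which is proved in Section 5. We close with open questions. The appendices contain the localization criterion and the argument with localized bases.

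## 2 Setting

Let $d\in\{2,3\}$ and $\mathcal H=\ell^2(\mathbb Z^d)\otimes\mathbb C^4$. We write $1_x$ for the projection onto the site $x$, $A_{xy}$ for the $4\times4$ blocks of an operator, and $\|\cdot\|_q$ for Schatten norms. On $\mathbb Z^d$ we use the maximum norm $|x|$. The box of radius $n$ around $x$ is $B_n(x)$, and $B_n=B_n(0)$. The restriction of $H$ to a set $\Lambda$ is $H_\Lambda$.

### 2.1 Mobility gaps

We use the deterministic notion of [10, Definition 2.5].

**Definition 2.1.** A compact interval $\Delta$ is a *mobility gap* of $H$ if the eigenvalues of $H$ in $\Delta$ have finite multiplicity, and there are $\nu$ and constants $C_n$ such that
$$\|f(H)_{xy}\|\le C_n(1+|x-y|)^{-n}(1+|x|)^{\nu}\qquad(n\in\mathbb N)\tag{2.1}$$
for all Borel functions $|f|\le1$ that are constant on each component of $\mathbb R\setminus\Delta$.

### 2.2 Time reversal and odd Fredholm operators

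Time reversal $\Theta$ is complex conjugation followed by $1\otimes i\sigma_2$ on $\mathbb C^4=\mathbb C^2\otimes\mathbb C^2$. Thus $\Theta^2=-1$.

For $d=2$, we call an operator $T$ *odd* if $\Theta T\Theta^{-1}=T^*$.

For $d=3$, we tensor $\mathcal H$ with an auxiliary $\mathbb C^2$, on which Hamiltonians and their projections act trivially. Let $\tilde\Theta$ be the product of $\Theta$ with the corresponding time reversal of the auxiliary factor. We call $T$ *odd* if $T=T^*$ and $\tilde\Theta T\tilde\Theta^{-1}=-T$.

The following is a form of the Atiyah–Singer stability theorem [5]; compare [28, 18].

**Lemma 2.2.** *Let $P$ be a projection commuting with $\Theta$, and $T$ an odd Fredholm operator on $\operatorname{ran}P$. Then $\dim\ker T \bmod 2$ is a locally constant function of $T^*T+P^\perp$ in the norm topology. In particular, it is unchanged by odd compact perturbations of $T$.*

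*Proof.* Every eigenvalue $t^2>0$ of $T^*T$ of finite multiplicity has even multiplicity. For $d=2$, the map $\Theta T/t$ is anti-unitary on the eigenspace and squares to $-1$. For $d=3$, $\tilde\Theta$ exchanges the eigenspaces of $T$ for $t$ and $-t$.

Hence $\dim\ker T$ has the parity of the rank of the spectral projection of $T^*T+P^\perp$ onto a small interval around $0$. This rank is stable under small perturbations. For the last claim, interpolate linearly. ∎

### 2.3 The index

Let $\hat x$ be the Euclidean unit vector in the direction of $x-(\frac12,\dots,\frac12)$. Put
$$F(x)=\hat x_1+i\hat x_2\quad(d=2),\qquad F(x)=\sum_{j=1}^3\hat x_j\sigma_j\quad(d=3),$$
where the Pauli matrices act on the auxiliary factor. Multiplication by $F$ is an odd unitary, and
$$\|F(x)-F(y)\|\le C\frac{|x-y|}{1+|x|}.\tag{2.2}$$
Splitting a commutator into its diagonals, as in [1] and [10, Lemma A.1], gives
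$$\|[A,F]\|_4\le C\sum_y|y|\Big(\sum_x\frac{\|A_{x+y,x}\|^4}{(1+|x|)^4}\Big)^{1/4}.\tag{2.3}$$

Suppose that $H$ commutes with $\Theta$ and that $E$ lies in a mobility gap. Let $P=\chi_{(-\infty,E)}(H)$. Raising (2.1) to a small power and using $\|P_{xy}\|\le1$, we get $\|P_{x+y,x}\|\le C(1+|y|)^{-10}(1+|x|)^{1/8}$. By (2.3), $[P,F]$ is compact. So $PFP$ is an odd Fredholm operator on $\operatorname{ran}P$, and we define
$$\mathcal N(H,E)=\dim\ker\big(PFP|_{\operatorname{ran}P}\big)\bmod2 .$$
This is the strong $\mathbb Z_2$ index of class AII [28, 15].

## 3 The model: a disordered Wilson–Dirac Hamiltonian

Let $\alpha_j=\sigma_1\otimes\sigma_j$ for $j=1,2,3$, and $\beta=\sigma_3\otimes1$. These four matrices anticommute. Let $h$ be the translation invariant operator with symbol
$$h(k)=\sum_{j=1}^3a_j(k)\alpha_j+w(k)(b\beta+\gamma),\qquad w(k)=\sum_{j=1}^d(1-\cos k_j),\qquad k\in[-\pi,\pi]^d .$$
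Here $b>|\gamma|$, and $a_j=\sin k_j$ for $j\le d$. For $d=2$ we set $a_3=\xi\sin(k_1+k_2)$ with $\xi\in\mathbb R$.

For $d=2$ and $\xi=0$ this is the lattice Bernevig–Hughes–Zhang model [8] studied in [20, 16]. A non-zero $\xi$ breaks spin conservation. The parameter $\gamma$ is the particle–hole asymmetry. The operator $h$ has range one. It commutes with $\Theta$ and with the inversion $\psi(x)\mapsto\beta\psi(-x)$.

The random Hamiltonian is
$$H=h+m\beta+\lambda V,$$
where the $V_x$ are i.i.d. real scalars with mean zero and variance one. We assume that their density $\rho$ is supported on a compact interval and is bounded above and away from zero on it. The uniform distribution is an example.

**Lemma 3.1.** *For $\kappa\in(0,1)$ there are $C$ and $0<m_0<\min(\frac12,b)$ such that, for $|m|\le m_0$, $|E|\le\kappa|m|$ and real $\eta$,*
$$\|(h(k)+m\beta-E-i\eta)^{-1}\|\le\frac{C}{|k|+|m|+|\eta|}.\tag{3.1}$$
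*The same constants work when $\gamma$ and $\xi$ are multiplied by a number in $[0,1]$.*

*Proof.* Near $k=0$ we have $h(k)=a\cdot\alpha+O(|k|^2)$ and $|a|\ge c|k|$. The eigenvalues of $a\cdot\alpha+m\beta$ are $\pm(|a|^2+m^2)^{1/2}$. So $E$ is at distance at least $c(|k|+|m|)$ from the spectrum of $h(k)+m\beta$.

Away from $k=0$, the eigenvalues $\gamma w\pm(|a|^2+b^2w^2)^{1/2}$ of $h(k)$ stay away from zero. The same bound then holds if $m_0$ is small. Self-adjointness gives the dependence on $\eta$. ∎

**Lemma 3.2.** *The index $\mathcal N(h+m\beta,0)$ equals $1$ for $-m_0\le m<0$, and $0$ for $0<m\le m_0$.*

*Proof.* By Lemmas 2.2 and 3.1 we may take $\gamma=\xi=0$. The normalized map $k\mapsto(\sin k_1,\dots,\sin k_d,m+bw(k))\in S^d$ has degree $\pm1$ for $-2b<m<0$ and degree $0$ for $m>0$. By the even and odd index theorems [7, 26], this degree is, up to sign, the Fredholm index appearing in each of the two cases below.

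For $d=2$, the Hamiltonian splits into two blocks under $i\alpha_1\alpha_2\beta$, and $\Theta$ exchanges them. So $PFP=T_+\oplus\Theta T_+^*\Theta^{-1}$. Its kernel has the parity of $\operatorname{index}T_+$.

For $d=3$, the Hamiltonian anticommutes with $\sigma_2\otimes1$. In the corresponding grading, $\operatorname{ran}P=\{(\psi,-u\psi)\}$ for a unitary $u$. Put $\Pi=(1+F)/2$ and $\Pi'=u^*\Pi u$. Then $PFP$ is unitarily equivalent to $\Pi+\Pi'-1$, whose kernel is
$$(\operatorname{ran}\Pi\cap\ker\Pi')\oplus(\ker\Pi\cap\operatorname{ran}\Pi').$$
Its dimension has the parity of $\operatorname{index}\Pi u\Pi$. ∎

The Born approximation to the self-energy at the clean transition is $\lambda^2$ times
$$\int h(k)^{-1}\frac{dk}{(2\pi)^d}=J(b\beta-\gamma),\qquad J=\int\frac{w}{|a|^2+(b^2-\gamma^2)w^2}\,\frac{dk}{(2\pi)^d}>0.\tag{3.2}$$

## 4 The phase diagram and our main result

### 4.1 The disorder-induced phase

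To express the failure of localization we use
$$\varphi_n(m,E)=\max_{|y|=n}\mathbb E\,\big\|\big((H_{B_n}-E)^{-1}\big)_{0y}\big\|^{1/32}.$$

**Theorem 4.1.** *Fix $\kappa\in(0,1)$. There are positive constants $\lambda_0,m_0,c_0,c_1,c_2$ such that the following holds for $0<\lambda\le\lambda_0$. Put*
$$\mu=e^{-c_1/\lambda}\quad(d=2),\qquad\mu=e^{-c_1/\lambda^2}\quad(d=3).$$
*There are numbers*
$$m_c=bJ\lambda^2+O(\lambda^{9/4}),\qquad E_c=\gamma J\lambda^2+O(\lambda^{9/4})\tag{4.1}$$
*with these properties, where $\Delta=\{E:|E-E_c|\le\kappa|m-m_c|\}$.*

1. *If $\mu\le|m-m_c|\le m_0$, then almost surely $\Delta$ is a mobility gap, and the spectrum in $\Delta$ is pure point.*
2. *For such $m$, almost surely and for all $E\in\Delta$,*
$$\mathcal N(H,E)=\begin{cases}1,&m<m_c,\\0,&m>m_c.\end{cases}$$
3. *If $|m-m_c|\le c_2\lambda$, then almost surely $\Delta\subset\operatorname{spec}H$.*
4. *There is $m_*$ with $|m_*-m_c|<\mu$ such that $\varphi_n(m_*,E_c)\ge c_0\lambda n^{-12}$ for all $n\ge3$.*

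Since $m_c>0$, the topological phase extends into masses for which the clean model is trivial.

**Corollary 4.2 (Topological Anderson insulator).** *For $\epsilon\in(0,1)$ there is $\lambda_1>0$ such that, for $0<\lambda,m\le\lambda_1$, the clean model is a trivial insulator at Fermi energy $0$, and almost surely:*

- *if $m\ge(1+\epsilon)(b+|\gamma|)J\lambda^2$, then $0$ lies in a mobility gap and $\mathcal N(H,0)=0$;*
- *if $m\le(1-\epsilon)(b-|\gamma|)J\lambda^2$, then $0$ lies in a mobility gap filled with dense point spectrum, and $\mathcal N(H,0)=1$.*

*Proof.* Take $\kappa$ close to $1$, and then $\lambda_1$ small. By (4.1), in both cases $\mu\le|m-m_c|\le m_0$ and $|E_c|\le\kappa|m-m_c|$. In the second case also $|m-m_c|\le c_2\lambda$. ∎

**Remark 4.3.** For $d=2$, the bulk-edge correspondence [10, Theorem 4.4] equates $\mathcal N$ with the regularized edge index of the half-plane restriction. That edge index is therefore non-trivial in the induced phase. If also $\xi=0$, then $H$ splits into two blocks as in Lemma 3.2. Each block has odd Hall conductance in this phase, so disorder creates a Chern insulator as well.

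### 4.2 A renormalized gap and a localization criterion

The main estimate says that a large finite sample very probably has a true gap around $E_c$.

**Theorem 4.4.** *Fix $\kappa\in(0,1)$, and let $m_0$ be as in Lemma 3.1. There is $c_1>0$ such that, for small $\lambda$, there are $m_c,E_c$ satisfying (4.1) with the following property. Let $\mu$ and $\Delta$ be as in Theorem 4.1, and let $H^{\mathbb T}$ be the operator on $B_n$, $n=\lceil\mu^{-2}\rceil$, with periodic boundary conditions. Then*
$$\mathbb P\big(\operatorname{spec}H^{\mathbb T}\cap\Delta\neq\emptyset\big)\le\mu^{33}\qquad(\mu\le|m-m_c|\le m_0).$$

The proof occupies Section 5. We combine it with a finite-volume criterion of the kind introduced in [2]. Appendix A proves a version that allows for matrix-valued hopping and for edge states.

**Proposition 4.5.** *Let $0<\lambda\le1$ and $|m|,|E|\le1$. For every finite $\Lambda$,*
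$$\mathbb E\,\big\|\big((H_\Lambda-E)^{-1}\big)_{xy}\big\|^{1/2}\le C\lambda^{-1/2}.\tag{4.2}$$
*There is $c_0>0$, independent of $\lambda$, such that the set*
$$\mathcal L=\{(m,E)\in(-1,1)^2:\ \varphi_n(m,E)<c_0\lambda n^{-12}\text{ for some }n\ge3\}$$
*is open and has the following properties.*

1. *For $(m,E)\in\mathcal L$, almost surely $E$ is not an eigenvalue. The Fermi projection satisfies $\mathbb E\|P_{y0}\|\le C_n(1+|y|)^{-n}$ for all $n$, locally uniformly on $\mathcal L$.*
2. *If $\Delta$ is a compact interval with $\{m\}\times\Delta\subset\mathcal L$, then almost surely $\Delta$ is a mobility gap. The spectrum in $\Delta$ is pure point, with multiplicities at most four.*

### 4.3 Stability of the index with respect to the Fermi energy

For $d=2$ the next statement is [10, Theorem 4.1]. The same idea works for $d=3$.

**Proposition 4.6.** *Suppose $H$ commutes with $\Theta$ and has a mobility gap $\Delta$, in which the spectrum is pure point with multiplicities at most four. Then $\mathcal N(H,E)$ is constant for $E\in\Delta$.*

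*Proof.* Let $E<E'$ lie in $\Delta$, and put $P=\chi_{(-\infty,E)}(H)$ and $Q=\chi_{[E,E')}(H)$. The odd operator $PFQ+QFP$ is compact, because $[Q,F]$ is. By Lemma 2.2,
$$\mathcal N(H,E')=\mathcal N(H,E)+\dim\ker\big(QFQ|_{\operatorname{ran}Q}\big)\mod2 .$$
In Appendix B we write $Q=\sum_n\Pi_n$, where the $\Pi_n$ project onto mutually orthogonal Kramers pairs localized near points $x_n$. We show there that
$$\tilde F=\sum_nF(x_n)\Pi_n$$
differs from $FQ$ by a compact operator. Since $\tilde F$ is an odd unitary on $\operatorname{ran}Q$, the last kernel has even dimension. ∎

### 4.4 Stability of the index with respect to the mass

Results of the following type go back to [27] for the Hall conductance. A general version was proved in [29] using the spectral localizer. We give a direct Fredholm argument.

**Proposition 4.7.** *For $(m,E)\in\mathcal L$, the index is almost surely equal to a constant. This constant is locally constant on $\mathcal L$.*

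*Proof.* Translating the potential amounts to translating $F$. By (2.2) this is an odd compact perturbation. Lemma 2.2 and ergodicity give the first claim.

Let $(m_j,E_j)\to(m,E)$ in $\mathcal L$, with Fermi projections $P_j$ and $P$. Since $E$ is almost surely not an eigenvalue, $P_j\to P$ strongly, almost surely. By (2.3), Jensen's inequality and stationarity,
$$\mathbb E\|[P_j-P,F]\|_4\le C\sum_y|y|\,\big(\mathbb E\|(P_j-P)_{y0}\|^4\big)^{1/4}.$$
The right side tends to zero by dominated convergence and Proposition 4.5(1).

Along a subsequence, $[F,P_j]$ therefore converges almost surely in norm to the compact operator $[F,P]$. Hence $P_j^\perp FP_j=P_j^\perp[F,P_j]$ converges in norm to $P^\perp FP$. For $T=PFP$ we have $T^*T+P^\perp=1-|P^\perp FP|^2$. By Lemma 2.2, the indices along the subsequence eventually equal the index at $(m,E)$. The original sequence was arbitrary, so the claim follows. ∎

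### 4.5 The proof of Theorem 4.1

Apply Theorem 4.4 with $(1+\kappa)/2$ in place of $\kappa$.

*Step 1: Localization.* Let $\mu\le|m-m_c|\le m_0$, $E\in\Delta$ and $n=\lceil\mu^{-2}\rceil$. Outside an event of probability $\mu^{33}$, the distance from $E$ to $\operatorname{spec}H^{\mathbb T}$ is at least $(1-\kappa)\mu/2$. The Combes–Thomas estimate [3, Chapter 10] then gives
$$\big\|\big((H^{\mathbb T}-E)^{-1}\big)_{0u}\big\|\le C\mu^{-1}e^{-c\mu n}\le Ce^{-c'/\mu}\qquad(|u|=n).$$
The operators $H^{\mathbb T}$ and $H_{B_n}$ differ only by bonds between sites with $|u|=n$. On the good event, use the resolvent identity and (4.2). On its complement, use Hölder's inequality and (4.2). This yields
$$\varphi_n(m,E)\le C\lambda^{-1}\big(n^2e^{-c''/\mu}+\mu^{30}\big)<c_0\lambda n^{-12}$$
for small $\lambda$. Thus $\{m\}\times\Delta\subset\mathcal L$, and Proposition 4.5 gives part 1.

*Step 2: The index.* By Proposition 4.7, the index at $E_c$ is constant on each of the two segments $\mu\le\pm(m-m_c)\le m_0$. At the outer endpoints, consider
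$$h+(\pm m_0+tm_c)\beta-tE_c+t\lambda V,\qquad0\le t\le1 .$$
By (3.1) these operators have a spectral gap at $0$ when $\lambda$ is small. Their Fermi projections are norm continuous in $t$, so Lemmas 2.2 and 3.2 determine the index. Proposition 4.6 extends its value from $E_c$ to all of $\Delta$. This proves part 2.

*Step 3: No spectral gap.* Almost surely, $V$ is nearly equal to any given $v\in\operatorname{supp}\rho$ on arbitrarily large boxes. Since $m$ is an eigenvalue of $h(0)+m\beta$, Weyl's criterion gives $m+\lambda\operatorname{supp}\rho\subset\operatorname{spec}H$. The support of $\rho$ contains a neighborhood of $0$, and part 3 follows from (4.1).

*Step 4: The transition.* The index differs at the two ends of $[m_c-\mu,m_c+\mu]\times\{E_c\}$. By Proposition 4.7, this segment is not contained in $\mathcal L$. That is part 4. ∎

## 5 The proof of Theorem 4.4 on the renormalized gap

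In this section, $C$ and $c$ depend only on $\kappa$, $h$ and $\rho$. We choose two small constants, first $\theta$ and then $\delta$. Finally $\lambda$ is taken small depending on both. Define $\ell$ and $K$ by
$$\lambda^2K\ell=\delta,\qquad K=\ell\ \ (d=2),\qquad K=1\ \ (d=3).\tag{5.1}$$
Then $\mu=e^{-\ell}$ has the form stated in Theorem 4.1. Let $\mathbb T$ be the torus of side $L=2\lceil\mu^{-2}\rceil+1$.

Our parameters are $p=(m,E,\eta)$ in
$$\mathcal P=[-1,1]^2\times[\mu^{40},1].$$
Put $M_p=m\beta-E-i\eta$. On $\mathbb T$, define
$$R=(h+M_p+\lambda V)^{-1},\qquad f_x=\|R1_x\|_2,\qquad S=\max_xf_x ,$$
and
$$s(p)=\mathbb E[1/S],\qquad D(p)=\mathbb E f_0^2 .$$
The operator $R$ is normal, with $\|R\|\le1/\eta$ and $\|R^{-1}\|\le C$. Hence $c\le S\le2/\eta$. The function $s$ is continuous on $\mathcal P$.

Our assumption on $\rho$ makes $V_x$ a Lipschitz function of a standard Gaussian. We may therefore use the Gaussian concentration and Poincaré inequalities [19]:
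$$\mathbb P(|g-\mathbb Eg|>t)\le2e^{-ct^2/\operatorname{Lip}(g)^2},\qquad\operatorname{Var}g\le C\,\mathbb E|\nabla g|^2.\tag{5.2}$$
Here $g$ is a function of $(V_x)_{x\in\mathbb T}$, and the metric is Euclidean.

### 5.1 Concentration of the resolvent

**Lemma 5.1.** *For every $p\in\mathcal P$,*
$$\mathbb P(S>2/s)\le2e^{-cs^2/\lambda^2},\qquad s\le C\sqrt D\,(s^2+\lambda^2)+C\lambda\sqrt\ell .$$

*Proof.* We have $\partial R/\partial V_y=-\lambda R1_yR$, so
$$\Big|\frac{\partial f_x}{\partial V_y}\Big|\le\lambda\|R1_yR1_x\|_2\le\lambda f_y\|1_yR1_x\|_2 .$$
Squaring and summing over $y$ gives $|\nabla f_x|\le\lambda Sf_x$. Hence $|\nabla S|\le\lambda S^2$ almost everywhere. It follows that $1/S$ is $\lambda$-Lipschitz and that $g_x=f_x/S^2$ is $3\lambda$-Lipschitz.

Applied to $1/S$, (5.2) gives the first claim, and also $\mathbb ES^{-4}\le C(s^4+\lambda^4)$.

Now $1/S=\max_xg_x$, and $\mathbb Eg_x$ does not depend on $x$. By (5.2) and a union bound,
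$$s\le\mathbb Eg_0+C\lambda\sqrt{\log|\mathbb T|}.$$
Finally, $\mathbb Eg_0\le\sqrt D\,(\mathbb ES^{-4})^{1/2}$ and $\log|\mathbb T|\le C\ell$. ∎

Define the set of good parameters by
$$\mathcal G=\{p\in\mathcal P:s(p)\ge s_0\},\qquad s_0=\theta K^{-1/2}.$$
By (5.1), $s_0^2/\lambda^2=\theta^2\ell/\delta$. If $\delta$ is small relative to $\theta$, then on $\mathcal G$ we have $\lambda\le s$ and $C\lambda\sqrt\ell\le s/2$. Lemma 5.1 then gives
$$\mathbb P(S>2/s)\le2\mu^{160}\le2\eta^4,\qquad s^{-2}\le CD\qquad(p\in\mathcal G).\tag{5.3}$$

Write $\bar R=\mathbb ER$. It is translation invariant, with symbol $\bar R(k)$ for $k\in\frac{2\pi}L\mathbb Z^d$.

**Lemma 5.2.** *For $p\in\mathcal G$, the operator $\bar R$ is invertible. For every deterministic vector $v$,*
$$\mathbb E\|(R-\bar R)v\|^2\le C\lambda^2s^{-2}\|\bar Rv\|^2,\tag{5.4}$$
*and the same holds for $R^*$. Moreover,*
$$D\le\frac{C}{|\mathbb T|}\sum_k\|\bar R(k)\|^2.\tag{5.5}$$

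*Proof.* Apply the Poincaré inequality to each component of $Rv$:
$$\mathbb E\|(R-\bar R)v\|^2\le C\lambda^2\,\mathbb E\sum_y\|R1_yRv\|^2\le C\lambda^2\,\mathbb E\big[S^2\|Rv\|^2\big].$$
Split the expectation according to whether $S\le2/s$. By (5.3),
$$\mathbb E\big[S^2\|Rv\|^2\big]\le4s^{-2}\,\mathbb E\|Rv\|^2+8\|v\|^2\le Cs^{-2}\,\mathbb E\|Rv\|^2 .$$
The last step uses $\|v\|\le C\|Rv\|$ and $s\le C$.

We have $\mathbb E\|Rv\|^2=\|\bar Rv\|^2+\mathbb E\|(R-\bar R)v\|^2$, and $\lambda^2s^{-2}\le\delta/(\theta^2\ell)$ is small. Thus
$$\mathbb E\|Rv\|^2\le2\|\bar Rv\|^2 .$$
This proves (5.4) and the invertibility of $\bar R$. Taking $v$ supported at the origin and using Plancherel's identity gives (5.5). By normality, $R^*$ has the same $f_x$ as $R$, so the argument applies to it too. ∎

### 5.2 The self-energy

For $p\in\mathcal G$, define the exact self-energy
$$\Sigma(k,p)=h(k)+M_p-\bar R(k)^{-1}.$$

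**Lemma 5.3.** *For $p,p'\in\mathcal G$,*
$$\|\Sigma(k,p)-\Sigma(0,p')\|\le\frac{C\lambda^2}{s(p)s(p')}\big(|k|+|p-p'|\big),\qquad\|\operatorname{Im}\Sigma(0,p)\|\le\frac{C\lambda^2}{s(p)^2}\,\eta .$$
*Furthermore, $\operatorname{Re}\Sigma(0,p)=\sigma_m(p)\beta-\sigma_E(p)$ with real scalars $\sigma_m,\sigma_E$.*

*Proof.* Let $R'$ be the resolvent at $p'$, and put $R^k=e^{-ik\cdot X}Re^{ik\cdot X}$. The two resolvents contain the same potential, so
$$R'-R^k=R'BR^k,\qquad B=h(\cdot+k)-h(\cdot)+M_p-M_{p'} .$$
The operator $B$ is deterministic and translation invariant, with $\|B\|\le C(|k|+|p-p'|)$.

Let $\iota$ embed $\mathbb C^4$ isometrically as the constant functions. Taking expectations and compressing by $\iota$ gives
$$\bar R'(0)-\bar R(k)=\bar R'(0)\big(h(k)-h(0)+M_p-M_{p'}\big)\bar R(k)+\mathbb E\big[\iota^*(R'-\bar R')B(R^k-\bar R^k)\iota\big].$$
Multiply by $\bar R'(0)^{-1}$ on the left and by $\bar R(k)^{-1}$ on the right. The result is
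$$\Sigma(0,p')-\Sigma(k,p)=\mathbb E\big[\bar R'(0)^{-1}\iota^*(R'-\bar R')\;B\;(R^k-\bar R^k)\iota\bar R(k)^{-1}\big].$$
Test this identity on unit vectors $u',u\in\mathbb C^4$, and apply the Cauchy–Schwarz inequality. On the right, use (5.4) with $v=e^{ik\cdot X}\iota\bar R(k)^{-1}u$, for which $\|\bar Rv\|=1$. On the left, use its version for $(R')^*$. This proves the first estimate.

The same computation with $k=0$ and $R'=R^*$ bounds $\Sigma(0,p)^*-\Sigma(0,p)$, and proves the second.

Inversion preserves the law of $V$, so $\Sigma(0,p)$ commutes with $\beta$. Since $\Theta R\Theta^{-1}=R^*$, the matrix $\operatorname{Re}\Sigma(0,p)$ also commutes with $\Theta$. A Hermitian matrix commuting with both is a real combination of $\beta$ and $1$. ∎

### 5.3 The critical point

Set $\varepsilon=\lambda^2/s_0^2=\delta/(\theta^2\ell)$. For fixed $\theta$ and $\delta$, we have $\varepsilon=O(\lambda)$.

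The functions $\sigma_m,\sigma_E$ are $C\varepsilon$-Lipschitz on $\mathcal G$. Extend each of them to $\mathbb R^3$ with the same Lipschitz constant. Define $(m_c,E_c)$ as the unique fixed point of the resulting contraction:
$$(m_c,E_c)=\big(\sigma_m(m_c,E_c,0),\ \sigma_E(m_c,E_c,0)\big).$$

Take $\theta\le1/4$. Every $p\in\mathcal P$ with $\eta=1$ then has $s\ge1/2\ge2s_0$, and so lies in $\mathcal G$. At $p=(0,0,1)$ the resolvent identity gives $\Sigma=O(\lambda)$. Hence $|m_c|+|E_c|=O(\lambda)$.

Write $\tilde m=m-m_c$ and $\tilde E=E-E_c$. For every $p\in\mathcal G$, Lemma 5.3 gives
$$\big\|\bar R(k)^{-1}-\big(h(k)+\tilde m\beta-\tilde E-i\eta\big)\big\|\le C\varepsilon\big(|k|+|\tilde m|+|\tilde E|+\eta\big).\tag{5.6}$$
It remains to show that $\mathcal G$ is large. Let
$$\mathcal C=\big\{p:\ |\tilde m|\le m_0,\ \ |\tilde E|\le\kappa|\tilde m|,\ \ \mu^{40}\le\eta\le1,\ \ |\tilde m|+\eta\ge\mu\big\}\subset\mathcal P .$$

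**Lemma 5.4.** *We have $\mathcal C\subset\mathcal G$. On $\mathcal C$,*
$$s^{-2}\le CD,\qquad D\le CK,\qquad D\le C\log\Big(2+\frac1{|\tilde m|+\eta}\Big).\tag{5.7}$$

*Proof.* Suppose first that $p\in\mathcal C\cap\mathcal G$, and put $t=|\tilde m|+\eta\ge\mu$. By (3.1), (5.6) and a Neumann series,
$$\|\bar R(k)\|\le\frac C{|k|+t}.$$
Then (5.5) gives
$$D\le CL^{-d}t^{-2}+C\int_{[-\pi,\pi]^d}\frac{dk}{(|k|+t)^2}.$$
This is at most $C\log(2+1/t)$ for $d=2$, and at most $C$ for $d=3$. Together with (5.3), this proves (5.7) at $p$. In particular, $s(p)\ge cK^{-1/2}$, with $c$ independent of $\theta$ and $\delta$.

Now fix $\theta\le\min(c/2,1/4)$. We have shown that $s$ takes no value in $[s_0,2s_0)$ on $\mathcal C$. Every point of $\mathcal C$ is joined to the plane $\eta=1$ by a vertical segment in $\mathcal C$, and $s\ge2s_0$ on that plane. By continuity, $s\ge2s_0$ throughout $\mathcal C$. ∎

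### 5.4 Completion of the proof

*The gap.* Let $\mu\le|\tilde m|\le m_0$, $E\in\Delta$ and $\eta=\mu^{40}$. Then $(m,E,\eta)\in\mathcal C$. An eigenvalue of $H^{\mathbb T}$ within $\eta$ of $E$ contributes at least $1/(2\eta^2)$ to $\operatorname{tr}R^*R$. The probability that there is one is therefore at most $2\eta^2|\mathbb T|D$.

Cover $\Delta$ by at most $C/\eta$ such intervals. By (5.7),
$$\mathbb P\big(\operatorname{spec}H^{\mathbb T}\cap\Delta\ne\emptyset\big)\le C\eta|\mathbb T|K\le C\mu^{34}\ell\le\mu^{33}.$$

*The location of the critical point.* The points $p_\eta=(m_c,E_c,\eta)$ with $\mu\le\eta\le1$ lie in $\mathcal C$. By Lemma 5.3 and (5.7), for $\max(\mu,\eta/2)\le\eta'\le\eta$,
$$\|\Sigma(0,p_\eta)-\Sigma(0,p_{\eta'})\|\le C\lambda^2\eta\log(2+1/\eta).$$
The fixed point equation gives $m_c\beta-E_c=\operatorname{Re}\Sigma(0,p_\mu)+O(\varepsilon\mu)$. Summing over dyadic scales from $\mu$ to $\eta_1=\lambda^{1/3}$, we obtain
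$$m_c\beta-E_c=\operatorname{Re}\Sigma(0,p_{\eta_1})+O\big(\lambda^{7/3}\log(1/\lambda)\big).\tag{5.8}$$

At $p_{\eta_1}$ the Born series converges in norm. Put $M=M_{p_{\eta_1}}$, $R_0=(h+M)^{-1}$ and $G=(R_0)_{00}$. Since the $V_x$ are independent, with mean zero and variance one,
$$\bar R=R_0+\lambda^2R_0GR_0+O(\lambda^3\eta_1^{-4}).$$
At $k=0$ we have $R_0(0)=M^{-1}$ and $\|M\|\le C\eta_1$. Inverting gives
$$\Sigma(0,p_{\eta_1})=\lambda^2G+O(\lambda^3\eta_1^{-2}).$$

Because $|m_c|+|E_c|\ll\eta_1$, (3.1) implies
$$\|(h(k)+M)^{-1}-h(k)^{-1}\|\le\frac{C\eta_1}{|k|\,(|k|+\eta_1)} .$$
Replacing the Riemann sum that defines $G$ by an integral costs $O(L^{-1}\eta_1^{-2})$. By (3.2), therefore,
$$G=J(b\beta-\gamma)+O\big(\eta_1\log(1/\eta_1)\big).$$
Inserting these estimates into (5.8) proves (4.1), and with it Theorem 4.4. ∎

## 6 Open questions

### 6.1 The critical window

Theorem 4.1 shows that localization fails somewhere in a window of width $2\mu$. It does not decide whether this happens at one mass or on an interval. A single transition is expected in the spin-conserving planar model, and a narrow metallic phase in the other cases.

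### 6.2 The width in two dimensions

The renormalization group analysis of [21] suggests that Theorem 4.1 holds with $\mu=e^{-c/\lambda^2}$ for $d=2$ as well. Our bound loses one factor of $\ell$ in (5.1), because we control the largest of the $f_x$ rather than a typical one.

### 6.3 Moderate disorder

Simulations show that the induced phase persists to disorder comparable with the bandwidth and then gives way to a trivial Anderson insulator. Our argument does not reach that second phase boundary.

# Appendices

## A Proof of Proposition 4.5

Write $G_\Lambda(x,y)=\big((H_\Lambda-E)^{-1}\big)_{xy}$. The steps below are adaptations of the fractional moment method [2, 3].

**The a priori bound.** For $x\neq y$, write $V_x=v+v'$ and $V_y=v-v'$. By the Schur complement formula, the block of $G_\Lambda$ on $\{x,y\}$ is $(\lambda v+Y)^{-1}$, where $Y$ is a Hermitian $8\times8$ matrix independent of $v$. Integrating over $v$ gives (4.2), since the joint density is bounded and compactly supported. The case $x=y$ is the same with $v=V_x$.

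The bound (4.2) provides uniform integrability. Hence $\varphi_n$ is continuous and $\mathcal L$ is open.

**Decay of the Green function.** If $x\in B\subset\Lambda$ and $y\in\Lambda\setminus B$, then
$$G_\Lambda(x,y)=-\sum_{u\in B,\ u'\in\Lambda\setminus B}G_B(x,u)H_{uu'}G_\Lambda(u',y).\tag{A.1}$$
Take $n\ge3$, $\Lambda=B_{4n}$, $x=0$ and $|y|=4n$. Apply (A.1) three times: with $B_n$, then with $B_{2n+1}$, and then with $B_n(z)$, where $z$ is the site reached after the second step. Since $|z|=2n+2$, the box $B_n(z)$ is disjoint from $B_n$ and does not contain $y$.

This bounds $\|G_\Lambda(0,y)\|$ by a sum of at most $Cn^6$ products $CXX'YY'$. Here $X$ and $X'$ are independent norms of center-to-boundary Green functions of boxes of radius $n$, and all four factors obey (4.2). Hölder's inequality gives
$$\mathbb E(XX'YY')^{1/32}\le\big(\mathbb EX^{1/28}\,\mathbb EX'^{1/28}\big)^{7/8}\big(\mathbb EY^{1/2}\,\mathbb EY'^{1/2}\big)^{1/16},$$
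$$\mathbb EX^{1/28}\le\varphi_n^{104/105}\big(\mathbb EX^{1/2}\big)^{1/105}.$$
Thus $\varphi_{4n}\le C\lambda^{-1/2}n^6\varphi_n^{3/2}$ whenever $\varphi_n\le1$.

Put $\psi_n=n^{12}\varphi_n/(c_0\lambda)$. If $c_0$ is small enough, then $\psi_n<1$ implies $\psi_{4n}\le\psi_n^{3/2}$. So on $\mathcal L$ we have $\psi_{4^jn}\le\psi_n^{(3/2)^j}$, for some $n$ with $\psi_n<1$.

Apply (A.1) once more, with the largest box $B_{4^jn}(x)$ that excludes $y$, and use the Cauchy–Schwarz inequality. Since $\log(3/2)/\log4>1/4$, we get
$$\mathbb E\|G_\Lambda(x,y)\|^{1/64}\le Ce^{-|x-y|^{1/4}}\tag{A.2}$$
for all $\Lambda\supset B_{|x-y|}(x)$. From here on, constants may depend on $\lambda$ and are locally uniform on $\mathcal L$.

**Eigenfunction correlators.** Let $I$ be an open interval with $\{m\}\times\bar I\subset\mathcal L$. We use spectral averaging [3]. In finite or infinite volume, the measure $\nu_x=\operatorname{tr}1_x\chi_{\bullet}(H)1_x$ satisfies
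$$\int\nu_x(A)\,\rho(V_x)\,dV_x\le C\lambda^{-1}|A|\tag{A.3}$$
for every Borel set $A$ that does not depend on $V_x$. In particular, a fixed energy is almost surely not an eigenvalue.

For $y\ne x$, the matrix
$$Z(E)=G_\Lambda(y,x)G_\Lambda(x,x)^{-1}=-\sum_{u\ne x}G_{\Lambda\setminus\{x\}}(y,u)H_{ux}$$
does not depend on $V_x$. By the Schur formula and (4.2), $\|G_\Lambda(x,x)^{-1}\|$ has a bounded moment of order $1/2$. So (A.2) gives $\mathbb E\|Z(E)\|^t\le Ce^{-c|x-y|^{1/4}}$ for $t=1/128$.

Let $\phi_j$ be an orthonormal eigenbasis of $H_\Lambda$, with eigenvalues $E_j$. By (A.3), almost surely $E_j\notin\operatorname{spec}H_{\Lambda\setminus\{x\}}$ whenever $\phi_j(x)\neq0$. In that case $\phi_j(y)=Z(E_j)\phi_j(x)$. Hölder's inequality and $\sum_j\|\phi_j(y)\|^2=4$ give
$$\sum_{E_j\in I}\|\phi_j(x)\|\,\|\phi_j(y)\|\le C\Big(\int_I\|Z(E)\|^t\,d\nu_x(E)\Big)^{1/(2-t)} .$$
Take expectations, using Jensen's inequality and (A.3). Then let $\Lambda\uparrow\mathbb Z^d$, using strong convergence for continuous functions supported in $I$ and Fatou's lemma. We obtain
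$$\mathbb E\sup_{|f|\le1}\|(f\chi_I)(H)_{xy}\|\le Ce^{-c|x-y|^{1/4}}.\tag{A.4}$$
By the RAGE theorem, the spectrum in $I$ is almost surely pure point.

If $\Delta\subset I$, each function in Definition 2.1 is a combination of two fixed smooth step functions and a bounded function supported in $I$. Smooth functions of $H$ have kernels that decay faster than any power, deterministically. Hence (A.4) gives part 1. Summing (A.4) against $(1+|x|)^{-4}(1+|x-y|)^n$ shows that (2.1) holds almost surely with $\nu=4$.

**Multiplicities.** Let $\mathcal K_x$ be the smallest closed $H$-invariant subspace containing $\operatorname{ran}1_x$. Neither $\mathcal K_x$ nor the restriction of $H$ to $\mathcal K_x^\perp$ depends on $V_x$. By (A.3), almost surely $\nu_x$ gives no mass to the countably many eigenvalues of this restriction, for every $x$.

Given an eigenvalue $E'$ of $H$, choose $x$ with $\nu_x(\{E'\})>0$. The eigenspace of $E'$ then lies in $\mathcal K_x$. It therefore equals $\chi_{\{E'\}}(H)\operatorname{ran}1_x$, and has dimension at most four. ∎

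## B Localized Kramers pairs

We complete the proof of Proposition 4.6. The construction of the basis is that of [12] and [10, Lemma B.2], carried out in Kramers pairs.

**The basis.** Let $\Pi$ be an eigenprojection of $H$ with eigenvalue in $\Delta$. Choose $x_0$ maximizing $\|\Pi_{xx}\|$, and a unit eigenvector $u$ of $\Pi_{x_0x_0}$ for its largest eigenvalue. Let $\phi$ be the normalization of $\Pi(\delta_{x_0}\otimes u)$. Since $\|\Pi_{xx_0}\|\le\|\Pi_{x_0x_0}\|$,
$$\|\phi(x)\|^2\le\frac{\|\Pi_{xx_0}\|^2}{\|\Pi_{x_0x_0}\|}\le\|\Pi_{xx_0}\| .$$
The vector $\Theta\phi$ is orthogonal to $\phi$ and obeys the same bound.

Subtract from $\Pi$ the projection onto this pair. The remainder again satisfies (2.1), with constants that are uniform over the eigenvalues. As $\operatorname{rank}\Pi\le4$, at most one repetition is needed.

We obtain $Q=\sum_n\Pi_n$, with mutually orthogonal $\Theta$-invariant projections $\Pi_n$ of rank two. They have centers $x_n$ such that, for some $\nu'$ and all $j$,
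$$\|1_x\Pi_n\|\le C_j(1+|x-x_n|)^{-j}r_n^{\nu'},\qquad r_n=1+|x_n| .$$

**Counting centers.** Let $\chi_n$ be the indicator of the ball of radius $r_n^{1/10}$ about $x_n$. Then $\|(1-\chi_n)\Pi_n\|\le C_jr_n^{-j}$ for every $j$. In particular, $\|\chi_n\Pi_n\|_2^2\ge1$ once $r_n$ is large.

Since $\sum_n\Pi_n\le1$, a finite set $\Lambda$ contains at most $4|\Lambda|$ of these balls with large $r_n$. The same argument with a fixed large ball shows that only finitely many $r_n$ lie below any given bound. Consequently:

- at most $Cr^d$ indices satisfy $r_n\le r$;
- each site $x$ lies in at most $C(1+|x|)^{3/10}$ of the balls.

**Compactness.** Write
$$FQ-\tilde F=\sum_n\big(F-F(x_n)\big)(1-\chi_n)\Pi_n+\sum_n\big(F-F(x_n)\big)\chi_n\Pi_n .$$
All terms have finite rank. The first series converges absolutely in norm.

In the second series, the $n$-th term has norm at most $Cr_n^{-9/10}$, by (2.2). The terms have orthogonal initial spaces, and the overlap of their supports was just bounded. Applying the Cauchy–Schwarz inequality at each site, the part of the series with $r_n\ge r$ has norm at most $Cr^{-9/10+3/20}$. This tends to zero as $r\to\infty$, so $FQ-\tilde F$ is compact. ∎
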